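\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\hypersetup{hidelinks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}
\title[The Levi problem in K\"ahler manifolds]
{Closed positive currents and the Levi problem in K\"ahler manifolds}
\author{Claude}
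\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that closed positive currents of bidimension $(1,1)$ are the only
obstruction to the Levi problem in a K\"ahler manifold. A relatively compact
locally pseudoconvex domain, with arbitrary boundary, is Stein unless its
closure supports such a current. A smoothly bounded pseudoconvex domain is a
proper modification of a Stein space unless its boundary supports one.
A K\"ahler manifold with a continuous plurisubharmonic exhaustion is Stein
if and only if it has no such current with compact support.
In particular, Oka's theorem holds for relatively compact domains in every
K\"ahler manifold with exact K\"ahler form, and a smoothly bounded pseudoconvex
domain is holomorphically convex whenever the second Betti number of its
boundary is zero. The proof constructs one positive supersolution for the
complex Laplacians of all Hermitian metrics at once.
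\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a connected K\"ahler manifold of complex dimension $n\geq2$, with
K\"ahler form $\omega$. By a \emph{domain} $\Omega\Subset X$ we mean a connected
relatively compact open set with nonempty boundary. It is \emph{locally
pseudoconvex} if every boundary point is the center of a coordinate ball whose
intersection with $\Omega$ is pseudoconvex. The Levi problem asks when such a
domain is Stein, or at least holomorphically convex.

Oka's theorem gives a positive answer in $\C^n$. It was extended to Stein
manifolds by Docquier and Grauert \cite{DG}, to projective spaces by Fujita and
Takeuchi \cite{Takeuchi}, and to manifolds with a strictly plurisubharmonic
function by Elencwajg \cite{Elencwajg}. Grauert found pseudoconvex domains in
tori on which all holomorphic functions are constant \cite{Grauert}; see
\cite{Siu} for the history. His domains need not contain a compact curve.
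They do contain objects of the following kind, and we show that every
counterexample has one in its closure.

\begin{definition}
A \emph{positive cycle} is a nonzero $d$-closed positive current of bidimension
$(1,1)$ on $X$ with compact support. A set \emph{carries} the cycle if it
contains its support.
\end{definition}
Compact complex curves are positive cycles. So are the currents defined by
transverse invariant measures of compact laminations by curves.

\begin{theorem}[Arbitrary boundaries]\label{thm:stein}
Let $\Omega\Subset X$ be a locally pseudoconvex domain in a K\"ahler manifold.
If $\overline\Omega$ carries no positive cycle, then $\Omega$ is Stein.
\end{theorem}

When the boundary is smooth, only the cycles lying in it matter. A manifold is
\emph{$1$-convex} if it is holomorphically convex and is obtained from a Stein
space by a proper modification at finitely many points.

\begin{theorem}[Smooth boundaries]\label{thm:smooth}
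Let $\Omega\Subset X$ be a pseudoconvex domain with smooth boundary in a
K\"ahler manifold. If $\partial\Omega$ carries no positive cycle, then $\Omega$
is $1$-convex.
\end{theorem}

For manifolds with a plurisubharmonic exhaustion the condition is also
necessary.

\begin{theorem}[Stein criterion]\label{thm:criterion}
Let $X$ be a K\"ahler manifold with a continuous plurisubharmonic exhaustion
function. Then $X$ is Stein if and only if it carries no positive cycle.
\end{theorem}

A positive cycle pairs positively with $\omega$. The hypotheses can therefore
be verified by topology alone.

\begin{corollary}\label{cor:topology}
Let $(X,\omega)$ be a K\"ahler manifold.
\begin{enumerate}
\item If $\omega$ is exact, then every locally pseudoconvex domain
$\Omega\Subset X$ is Stein, and $X$ is Stein as soon as it has a continuous
plurisubharmonic exhaustion. This applies whenever $H^2(X,\R)=0$, for instance
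to the universal cover of an aspherical K\"ahler manifold.
\item Let $\Omega\Subset X$ be pseudoconvex with smooth boundary. If
$H^2(\partial\Omega,\R)=0$, then $\Omega$ is $1$-convex. If
$H^2(\Omega,\R)=0$, then $\Omega$ is Stein.
\end{enumerate}
\end{corollary}

The closest earlier work is that of Sibony \cite[Theorems~1.3 and~4.3]{Sibony}.
He proved the analogues of Theorems~\ref{thm:smooth} and~\ref{thm:criterion},
on arbitrary complex manifolds, under the assumption that there is no nonzero
\emph{$\ddbar$-closed} positive current on the set in question. By the
Hahn--Banach theorem, this amounts to having a strictly plurisubharmonic
function near the set. Our hypothesis provides no such function, and there need
not be one near $\partial\Omega$: a compact Levi-flat hypersurface always
carries a $\ddbar$-closed positive current, but often carries no closed one.
Results in this direction were known in special geometric settings. They include
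disc bundles \cite{DO} and other fiber bundles \cite{Takakura}, complements of
real analytic Levi-flat hypersurfaces and of limit sets of foliations in
surfaces \cite{Brunella,Canales,DDK}, and surfaces with a real analytic
plurisubharmonic exhaustion \cite{MST}. Our theorems hold in every dimension
and assume no foliation or bundle structure. They do use the K\"ahler
hypothesis.

Our starting point is the Levi criterion of Yin \cite[Theorem~1.2]{Yin}, which
arose from the uniqueness problem for Gauduchon metrics. For a Hermitian metric
$\alpha$, write $P_\alpha=-\tr_\alpha\ii\ddbar$. The criterion says that
\emph{some} $P_\alpha$ is subcritical exactly when a function bounded from above
has \emph{one} positive Levi direction at each point. We need the opposite
extreme. Under the hypothesis of Theorem~\ref{thm:stein}, we construct
$\lambda>0$ and a plurisubharmonic function $v<0$ on $\Omega$ with
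\begin{equation}\label{eq:eigen}
\ii\ddbar v\geq\lambda|v|\,\omega .
\end{equation}
Thus $-v$ is a positive weak supersolution of
$P_\alpha-\lambda\tr_\alpha\omega$ for \emph{every} $\alpha$. The function $v$
may have poles. However, $-\log(-v)$ is strictly plurisubharmonic and has no
Lelong numbers, so it can be regularized.

Several ingredients come from elsewhere. The duality arguments follow Sullivan
\cite{Sullivan} and Harvey--Lawson \cite{HL}. Monge--Amp\`ere equations were used
to produce positivity by Demailly and P\u aun \cite{DP}, and the Cauchy--Schwarz
step in Lemma~\ref{lem:test} adapts an argument of Chiose \cite{Chiose} and
Popovici \cite{Popovici}. A bounded primitive is used as by Donnelly--Fefferman
\cite{DF} and Gromov \cite{Gromov}, and the resulting inequality is iterated as
by B\l ocki \cite{Blocki}. The regularization draws on
\cite{Kiselman,Demailly92,BK}.

Section~\ref{sec:prelim} fixes notation and lists the results we quote.
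Section~\ref{sec:ineq} proves the integral inequalities, and
Section~\ref{sec:super} constructs $v$. Section~\ref{sec:arbitrary} proves
Theorems~\ref{thm:stein} and~\ref{thm:criterion}. Section~\ref{sec:smooth}
proves Theorem~\ref{thm:smooth}. Section~\ref{sec:applications} contains
applications and examples.

\section{Preliminaries}\label{sec:prelim}
We collect the standard tools, and then prepare the domain for a Dirichlet
problem.

\subsection{Notation and quoted results}
We write psh for plurisubharmonic. Put $d^c=\frac{\ii}2(\bar\partial-\partial)$,
so that $dd^c=\ii\ddbar$, and put $\omega_u=\omega+dd^cu$. For a real $1$-form
$\xi$ let $[\xi]=\ii\,\xi^{1,0}\wedge\xi^{0,1}$. Then
$[df]=df\wedge d^cf=4[d^cf]$. For an $(n-1,n-1)$-form $\Theta\geq0$ we have
\begin{equation}\label{eq:cs}
|\xi\wedge\zeta\wedge\Theta|\leq
2([\xi]\wedge\Theta)^{1/2}([\zeta]\wedge\Theta)^{1/2}.
\end{equation}

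\begin{proposition}[Guan--Li {\cite[Theorem~1.1]{GL}}]\label{prop:GL}
Let $(\overline D,\omega)$ be a compact Hermitian manifold with smooth boundary,
and let $H>0$ be smooth on $\overline D\times\R$. Suppose that
$\underline u\in C^\infty(\overline D)$ satisfies $\omega_{\underline u}>0$ and
$\omega_{\underline u}^n\geq H(x,\underline u)\omega^n$. Then there is
$u\in C^\infty(\overline D)$ with $\omega_u>0$, $\omega_u^n=H(x,u)\omega^n$, and
$u=\underline u$ on $\partial D$.
\end{proposition}

We also use the following facts; see \cite[Chapters~I and~III]{DemaillyBook}
for the first four.
\begin{enumerate}
\item[(F1)] Let $f_k\leq0$ satisfy $dd^cf_k\geq-\eps_k\omega$, with $\eps_k\to0$,
on open sets which exhaust a connected manifold. If the integrals of the $f_k$
against a fixed smooth probability measure with compact support are bounded,
then a subsequence converges in $L^1_\loc$ to a psh function.
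\item[(F2)] (Chern--Levine--Nirenberg.) If $\omega_u\geq0$ and $|u|\leq R$ on a
fixed neighborhood of a compact set $K'$, with $R\geq1$, then
$\int_{K'}\omega^k\wedge\omega_u^{n-k}\leq CR^{n-k}$. A bounded psh function
$a\geq0$ has $da\in L^2_\loc$ and $dd^c(a^2)\geq2[da]$.
\item[(F3)] If $f$ is psh on an open set of $\C^n$, then
$\sup_{|y-x|<s}f(y)$ is continuous in $(x,s)$ and convex in $\log s$. With
$s=|e^\zeta|$, it is psh in $(x,\zeta)$.
\item[(F4)] (Kiselman \cite{Kiselman}.) Let $U\subset\C^n\times\C$ be
pseudoconvex, with left half planes as fibers. If $f(x,\zeta)$ is psh on $U$ and
independent of $\operatorname{Im}\zeta$, then $\inf_\zeta f(x,\zeta)$ is psh
provided it is finite.
\item[(F5)] (Richberg; see \cite[\S2]{Demailly92}.) A continuous function with
$dd^cf\geq-C\omega$ is within distance $1$ of a smooth function with
$dd^c\tilde f\geq-(C+1)\omega$.
\item[(F6)] (Narasimhan \cite{Narasimhan}.) A manifold with a continuous
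exhaustion which is strictly psh is Stein. If the exhaustion is strictly psh
outside a compact set, the manifold is $1$-convex.
\end{enumerate}
Finally, let $f_i$ be psh with $dd^cf_i\geq\gamma_i\geq0$, where the forms
$\gamma_i$ have locally integrable coefficients. If $G$ is smooth, convex, and
nondecreasing in each variable, then local convolution and Fatou's lemma give
\begin{equation}\label{eq:chain}
dd^cG(f_1,f_2)\geq\sum_i\partial_iG(f_1,f_2)\,\gamma_i .
\end{equation}

\begin{lemma}[cf.\ \cite{Sullivan}]\label{lem:sullivan}
If a compact set $F\subset X$ carries no positive cycle, then there is a smooth
real $1$-form $\eta$ on $X$ with $(d\eta)^{1,1}\geq\omega$ near $F$.
\end{lemma}
\begin{proof}
The positive currents $S$ of bidimension $(1,1)$ with support in $F$ and
$\langle S,\omega\rangle=1$ form a weakly compact convex set. Its image under
$d$ does not contain $0$. By the Hahn--Banach theorem there is $\eta$ with
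$\langle S,d\eta\rangle\geq2$ for all such $S$. Currents supported at single
points give $(d\eta)^{1,1}\geq2\omega$ on $F$.
\end{proof}

\subsection{The domain}
Until the end of Section~\ref{sec:smooth}, $\Omega\Subset X$ is a locally
pseudoconvex domain, and we are in one of two cases.
\begin{enumerate}
\item[(A)] $\overline\Omega$ carries no positive cycle.
\item[(B)] $\partial\Omega$ is smooth and carries no positive cycle.
\end{enumerate}
Lemma~\ref{lem:sullivan} gives a form $\eta$ and a compact set $K\subset\Omega$,
empty in case (A), with
\begin{equation}\label{eq:eta}
[\eta]\leq L_0^2\omega,\qquad (d\eta)^{1,1}\geq\omega-C\,1_K\,\omega
\qquad\text{on }\Omega .
\end{equation}

Fix finitely many charts $z_j:U_j\to\{|z|<4\}$, each extending to a neighborhood
of $\overline U_j$, such that the sets $\{|z_j|<1\}$ cover $\overline\Omega$ and
each $\Omega\cap U_j$ is pseudoconvex. Put $\Omega_j=\Omega\cap\{|z_j|<2\}$.
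Let $\delta$ be the minimum of $1$ and the distance to $\partial\Omega$. Let
$\delta_j$ be the Euclidean distance to the boundary of $\Omega\cap U_j$ in the
chart $z_j$. Then $-\log\delta_j$ is psh, and $\delta_j$ is comparable to
$\delta$ on $\Omega\cap\{|z_j|<3\}$.

We write $B_j(x,s)$ for a Euclidean ball in the chart $z_j$, and $\av_B$ for the
Euclidean average over a ball $B$. A \emph{test ball} is a ball $B=B_j(x,s)$
with $x\in\Omega_j$ and $s\leq\delta_j(x)/8$. For such a ball put
$\ell(B)=1+\log(1/s)$. We also fix a smooth probability measure $\nu$ with
compact support in $\Omega$. Constants $c,C>0$ may depend on all these data.

\begin{lemma}\label{lem:glue}
Let $W\subset\Omega$ be open, $\theta\in\R$, and $\eps>0$. Let $f_j$ be
continuous on $W\cap\Omega_j$, with $dd^cf_j\geq\theta\omega$ and
$|f_j-f_k|\leq\eps$ on overlaps. Then there is a continuous function $f$ on $W$
with $|f-f_j|\leq4\eps$ and $dd^cf\geq(\theta-C\eps)\omega$.
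\end{lemma}
\begin{proof}
Take $f=\max_j(f_j-\eps|z_j|^2)$, the maximum being over the $j$ with
$x\in\Omega_j$. Where $|z_j|^2>3$, the $j$th entry is smaller than an entry with
$|z_k|<1$. So $f$ is locally the maximum of a fixed finite family.
\end{proof}

\begin{lemma}\label{lem:psi}
There is a smooth function $\psi\geq0$ on $\Omega$ with
$\psi\geq c\log(1/\delta)-C$ and $dd^c\psi\geq-\omega/2$. In case (B) we can
arrange that $dd^c\psi\geq[d\psi]-\omega/2$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:glue} to $f_j=-\log\delta_j$, use (F5), and rescale. In
case (B) let $\varrho$ be a smooth defining function, negative on $\Omega$.
Pseudoconvexity gives
$dd^c\varrho(\xi,\bar\xi)\geq-C(|\varrho||\xi|^2+|\partial\varrho(\xi)||\xi|)$
on $\Omega$; see \cite[(2.1)]{Sibony}. Hence $f=-\log(-\varrho)$ satisfies
$dd^cf\geq\frac12[df]-C\omega$. Take $\psi=c(f+C)$ with $c$ small.
\end{proof}

An \emph{admissible pair} $(D,u)$ consists of a sublevel set $D=\{\psi<R\}$,
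where $R$ is a regular value, and a function $u\in C^\infty(\overline D)$ with
$\omega_u>0$ and $u=0$ on $\partial D$. For such a pair we always write
\[
g=\max\{-u,0\},
\]
extended by zero to $\Omega$.

\begin{lemma}\label{lem:dirichlet}
Let $D=\{\psi<R\}$ be as above and let $\eps>0$. Let $F\geq0$ be smooth on
$\overline D\times\R$, nondecreasing in the second variable, with
$F(x,\psi(x)-R)\leq2^{-n-1}$. Then there is an admissible pair $(D,u)$ with
$-R\leq u\leq1$ such that
\[
\omega_u^n\geq F(x,u)\omega^n\ \text{ on }D,\qquad
\omega_u^n\leq(F(x,u)+\eps)\omega^n\ \text{ on }\{u\leq0\}.
\]
\end{lemma}
\begin{proof}
We may assume $\eps\leq2^{-n-1}$. Put $H(x,t)=F(x,t)+\eps^{1-t}$. The function
$\underline u=\psi-R\leq0$ satisfies $\omega_{\underline u}\geq\omega/2$ and
$H(x,\underline u)\leq2^{-n}$. Apply Proposition~\ref{prop:GL} on each component
of $D$. Since $H$ is strictly increasing in $t$, the maximum principle gives
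$u\geq\underline u\geq-R$. At an interior maximum of $u$ we have
$\eps^{1-u}\leq H\leq1$, so $u\leq1$.
\end{proof}

\section{Integral inequalities}\label{sec:ineq}
The form $\eta$ gives a Poincar\'e inequality along every closed positive form.
We apply it to products of K\"ahler forms, one of which is $\omega_u$. The
constants in this section do not depend on the admissible pair.

\begin{lemma}\label{lem:poincare}
Let $a$ be psh on $\Omega$, with $0\leq a\leq1$ and $a=0$ on $K$. Then
\[
\int a^2g^3\,\omega\wedge\omega_u^{n-1}\leq C_0\int g^2\omega_u^n,
\qquad C_0=180L_0^2 .
\]
\end{lemma}
\begin{proof}
Put $\Theta=\omega_u^{n-1}$ and $f=g^{3/2}$. The function $f$ is $C^1$ and
vanishes on $\partial D$. Let $I$ be the left side. By \eqref{eq:eta}, Stokes'
theorem, and \eqref{eq:cs},
\[
I\leq\int(af)^2d\eta\wedge\Theta=-2\int af\,d(af)\wedge\eta\wedge\Theta
\leq4L_0I^{1/2}\Big(\int[d(af)]\wedge\Theta\Big)^{1/2}.
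\]
Thus $I\leq32L_0^2(J+J')$, where $J=\int[df]\wedge\Theta$ and
$J'=\int f^2[da]\wedge\Theta$. By (F2), $J'$ is finite and
\[
J'\leq\tfrac12\int f^2dd^c(a^2)\wedge\Theta
=-2\int af\,df\wedge d^ca\wedge\Theta\leq2(JJ')^{1/2}.
\]
So $J'\leq4J$. Finally
$J=\frac94\int g[dg]\wedge\Theta=\frac98\int g^2dd^cu\wedge\Theta
\leq\frac98\int g^2\omega_u^n$.
\end{proof}

\begin{lemma}\label{lem:weighted}
On $\overline D$, let $\beta$ be a Hermitian metric, $\zeta$ a smooth real
$1$-form, $h$ a smooth function, and $\gamma\geq0$ a bounded $(1,1)$-form.
Assume that
\[
[\zeta]\leq L^2\beta,\qquad [dh]\leq(16L)^{-2}\beta,\qquad
(d\zeta)^{1,1}\geq\beta-\gamma .
\]
Then, for $p\geq2$ and every smooth closed $(n-1,n-1)$-form $\Theta\geq0$,
\[
\int e^hg^{p+1}\beta\wedge\Theta\leq
\frac{24L^2(p+1)^2}{p}\int e^hg^p\omega_u\wedge\Theta
+4\int e^hg^{p+1}\gamma\wedge\Theta .
\]
\end{lemma}
\begin{proof}
Call the three integrals $I$, $H$, $G$, in order, and put
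$J=\int e^hg^{p-1}[dg]\wedge\Theta$. By Stokes' theorem and \eqref{eq:cs},
\[
I\leq G-\int d(e^hg^{p+1})\wedge\zeta\wedge\Theta
\leq G+2L(p+1)(IJ)^{1/2}+\tfrac18I .
\]
Hence $I\leq2G+6L^2(p+1)^2J$. Since $u=-g$ where $g>0$, we also have
\[
H\geq\int e^hg^pdd^cu\wedge\Theta=\int d(e^hg^p)\wedge d^cg\wedge\Theta
\geq pJ-\frac{(IJ)^{1/2}}{16L}\geq\frac p2J-\frac I{512L^2p}.
\]
Substitute the resulting bound for $J$ in the first inequality. The coefficient
of $I$ on the right is $6(p+1)^2/(256p^2)<1/2$, so this term can be absorbed.
\end{proof}

The next estimate loses only a logarithm of the radius, however close the ball
is to $\partial\Omega$. This is what allows an arbitrary boundary in
Theorem~\ref{thm:stein}.

\begin{lemma}\label{lem:average}
Let $B=B_j(x,s)$ be a test ball. In case (A),
\begin{equation}\label{eq:avA}
\av_Bg^{n+2}\leq C\ell(B)^n\int g^2\omega_u^n .
\end{equation}
In case (B) there are constants $\kappa_0,\kappa_1,\delta_0>0$ such that, if
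$\delta(x)\leq\delta_0$,
\begin{equation}\label{eq:avB}
\av_Bg^{n+2}\leq C\ell(B)^n\delta(x)^{\kappa_1}
\Big(\int e^{\kappa_0\psi}g^2\omega_u^n
+\sum_{k=1}^n\int_Kg^{k+2}\omega^k\wedge\omega_u^{n-k}\Big).
\end{equation}
\end{lemma}
\begin{proof}
Write $\ell=\ell(B)$. Fix a cutoff $\chi$ with compact support in $\{|z|<4\}$
and equal to one on $\{|z|\leq3\}$. Put
\[
\phi=\ell^{-1}\chi(z_j)\log\big(|z_j-z_j(x)|^2+s^2\big).
\]
Then $|\phi|\leq C$ and $dd^c\phi\geq-C\omega$ on $X$, and
$dd^c\phi\geq c\,\ell^{-1}s^{-2}\omega$ on $B$. The constants do not depend on
$B$. Put $\psi^*=0$ in case (A) and $\psi^*=\psi$ in case (B). For a large
constant $C_1$ define
\[
\beta=C_1\omega+dd^c(e^\phi+\psi^*),\qquad
\zeta=C_1\eta+d^c(e^\phi+\psi^*).
\]
The form $\beta$ is closed. Since $dd^ce^\phi=e^\phi(dd^c\phi+[d\phi])$,
Lemma~\ref{lem:psi} gives
\[
\beta\geq\omega+c[d\phi]+[d\psi^*]\ \text{ on }\Omega,\qquad
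\beta\geq c\,\ell^{-1}s^{-2}\omega\ \text{ on }B .
\]
By \eqref{eq:eta}, we have $[\zeta]\leq L^2\beta$ with $L$ independent of $B$,
and $(d\zeta)^{1,1}\geq\beta-C1_K\omega$.

Put $\kappa_0=1/(16L)$ and $h=\kappa_0\psi^*$. Apply Lemma~\ref{lem:weighted}
with $\Theta=\beta^k\wedge\omega_u^{n-1-k}$ and $p=k+2$, for $k=0,\dots,n-1$.
The $n$ inequalities combine to give
\[
\int e^hg^{n+2}\beta^n\leq C\int e^hg^2\omega_u^n
+C\sum_{k=0}^{n-1}\int_Ke^hg^{k+3}\,\omega\wedge\beta^k\wedge\omega_u^{n-1-k}.
\]
The left side is at least $c\,\ell^{-n}(\inf_Be^h)\av_Bg^{n+2}$. This proves
\eqref{eq:avA}. In case (B), $\inf_Be^h\geq c\,\delta(x)^{-\kappa_1}$ for some
$\kappa_1>0$. If $\delta_0$ is small, then $x$ is at a definite distance from
$K$, so $\beta\leq C\omega$ on $K$. This proves \eqref{eq:avB}.
\end{proof}

\section{A common supersolution}\label{sec:super}
Inequality \eqref{eq:eigen} is linear in $v$. We satisfy it against one test
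form at a time by solving a Monge--Amp\`ere equation, and then against all test
forms by convexity.

\begin{proposition}\label{prop:super}
Let $a$ be as in Lemma~\ref{lem:poincare}, with $a=1$ in case (A). Put
$\lambda=1/(2nC_0)$. There is a psh function $v<0$ on $\Omega$ with
\begin{equation}\label{eq:super}
dd^cv\geq\lambda a^2|v|\,\omega .
\end{equation}
In case (A) we can also require $\av_B|v|\leq C\ell(B)$ for every test ball $B$.
\end{proposition}

Let $\mathcal S$ be the set of psh functions $v\leq0$ on $\Omega$ with
$\int v\,d\nu=-1$. It is convex, and it is compact in $L^1_\loc$ by (F1). Its
elements are negative by the maximum principle. In case (A) put
\[
N(v)=\sup_B\ell(B)^{-1}\av_B|v|\in[0,\infty],
\]
where $B$ runs over the test balls. In case (B) put $N=0$. The function $N$ is
convex and lower semicontinuous on $\mathcal S$. A \emph{test form} is a smooth
$(n-1,n-1)$-form $T\geq0$ with compact support in $\Omega$.

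\begin{lemma}\label{lem:test}
There is a constant $C_2$ with the following property. For every test form $T$
there is $v\in\mathcal S$ such that, with $E=\int a^2|v|\,T\wedge\omega$,
\[
E^2\leq nC_0(1+E)\int v\,dd^cT,\qquad N(v)\leq C_2(1+E).
\]
\end{lemma}
\begin{proof}
Put $\tau=T\wedge\omega$. Let $b$ be smooth with $0\leq b\leq1$, and put
$\mu=b^2\tau+\nu$. We will find $v\in\mathcal S$ such that, with
$E_b=\int b^2|v|\tau$,
\begin{equation}\label{eq:withb}
\Big(\int ab|v|\tau\Big)^2\leq nC_0(1+E_b)\int v\,dd^cT,\qquad
N(v)\leq C_2(1+E_b).
\end{equation}
The lemma follows by letting $b\to a$ almost everywhere, since $\mathcal S$ is
compact and $N$ is lower semicontinuous.

\emph{The equation.} Let $\vartheta$ be a smooth positive increasing function
with $\vartheta(t)=1/(2-t)$ for $t\leq1$. For $A\geq1$ put
$F(x,t)=A\vartheta(t)\,\mu/\omega^n$. Since $\mu$ has compact support,
Lemma~\ref{lem:dirichlet} applies for all large regular values $R$. Choose
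$R\geq A$ so that $D$ contains the supports of $T$ and $\nu$. Choose $\eps$ with
$\eps R^2\int_\Omega\omega^n\leq1$. Put
\[
q=2-u\geq1,\qquad m=\int q\,d\nu\geq1 .
\]
Since $g\leq R$ and $g\leq q$, the solution satisfies
\begin{equation}\label{eq:energy}
\omega_u^n\geq\frac Aq\,\mu,\qquad
\int g^2\omega_u^n\leq A\int q\,d\mu+1 .
\end{equation}

\emph{The normalization.} Fix a nonzero cutoff $\chi\geq0$ supported where the
density of $\nu$ is positive. On its support,
$\omega_u\wedge\omega^{n-1}\geq c(A/q)^{1/n}\omega^n$ by the
arithmetic--geometric mean inequality. Jensen's inequality then gives
\[
c\,(A/m)^{1/n}\leq\int\chi\,\omega_u\wedge\omega^{n-1}
=\int\chi\,\omega^n-\int q\,dd^c\chi\wedge\omega^{n-1}\leq Cm .
\]
Hence
\begin{equation}\label{eq:mass}
A\leq Cm^{n+1},
\end{equation}
with $C$ independent of $T$, $b$, and $A$. In particular $m\to\infty$ as
$A\to\infty$. The functions $-q/m$ satisfy $dd^c(-q/m)\geq-\omega/m$. By (F1)
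they converge in $L^1_\loc$, along a sequence $A\to\infty$, to some
$v\in\mathcal S$. Along this sequence,
\begin{equation}\label{eq:limits}
\frac1m\int q\,d\mu\to1+E_b,\qquad
\frac1m\int\omega_u\wedge T\to\int v\,dd^cT .
\end{equation}

\emph{The first inequality.} Let $\lambda_1$ be the least eigenvalue of
$\omega_u$ with respect to $\omega$. Then $\omega_u\wedge T\geq\lambda_1\tau$
and $n\,\omega\wedge\omega_u^{n-1}\geq\lambda_1^{-1}\omega_u^n$. As densities,
therefore,
\[
(\omega_u\wedge T)\,(n\,\omega\wedge\omega_u^{n-1})\geq\tau\,\omega_u^n
\geq\frac Aq\,b^2\tau^2 .
\]
Multiply by $a^2g^3$, take square roots, and integrate. The Cauchy--Schwarz
inequality, Lemma~\ref{lem:poincare}, and \eqref{eq:energy} give
\[
A\Big(\int ab\,g^{3/2}q^{-1/2}\tau\Big)^2\leq
nC_0\Big(A\int q\,d\mu+1\Big)\int\omega_u\wedge T .
\]
We have $q-3\leq g^{3/2}q^{-1/2}\leq q$. Divide by $Am^2$ and use
\eqref{eq:limits}. This gives the first inequality in \eqref{eq:withb}.

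\emph{The second inequality.} Only case (A) needs a proof. By \eqref{eq:avA},
\eqref{eq:energy}, and \eqref{eq:mass},
\[
\av_B(g/m)^{n+2}\leq C\ell(B)^n\,\frac1m\int q\,d\mu .
\]
Since $|g-q|\leq2$, the functions $g/m$ converge to $|v|$ in $L^1(B)$.
H\"older's inequality gives $\av_B|v|\leq C\ell(B)(1+E_b)$, with $C$
independent of $B$, $T$, and $b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:super}]
For $v\in\mathcal S$ and a test form $T$ put
\[
Q(v,T)=\int v\,dd^cT-\lambda\int a^2|v|\,T\wedge\omega,\qquad
G(v,T)=Q(v,T)-\lambda N(v)/C_2 .
\]
The function $G$ is concave and upper semicontinuous in $v$, and affine in $T$.
For the function $v$ given by Lemma~\ref{lem:test}, we have
\[
\int v\,dd^cT\geq\frac{2\lambda E^2}{1+E}\geq2\lambda(E-1).
\]
Hence $G(v,T)\geq\lambda(E-2)-\lambda(1+E)=-3\lambda$.

Consider the compact sets
$\mathcal S_T=\{v\in\mathcal S:G(v,T)\geq-4\lambda\}$. Suppose that
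$\mathcal S_{T_1},\dots,\mathcal S_{T_k}$ have no common point. The set of
$y\in\R^k$ for which some $v\in\mathcal S$ satisfies $y_i\leq G(v,T_i)$ for all
$i$ is convex, and it misses the orthant $\{y_i>-4\lambda\text{ for all }i\}$.
A separating hyperplane gives weights $t_i\geq0$, with sum one, such that
$G(v,\sum t_iT_i)\leq-4\lambda$ for all $v\in\mathcal S$. This contradicts the
previous paragraph.

By compactness, some $v$ lies in every $\mathcal S_T$. Taking $T=0$ gives
$N(v)\leq4C_2$. Replacing $T$ by its large multiples gives $Q(v,T)\geq0$ for
every test form, which is \eqref{eq:super}.
\end{proof}

\section{Arbitrary boundaries}\label{sec:arbitrary}
The logarithm of a negative psh function changes very little from one small
scale to the next. It can therefore be regularized, at a scale proportional to
the boundary distance, with an arbitrarily small loss of positivity. We write
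\[
M_jf(x,s)=\sup_{B_j(x,s)}f .
\]

\begin{proposition}\label{prop:regularize}
For every $\theta>0$ there are $\eps>0$ and $t\in(0,1/32)$ with the following
property. Let $V<0$ be psh on $\Omega$, put $\varphi=-\log(-V)$, and let
$W\subset\Omega$ be open. Let $\varphi_j$ be psh functions on $\Omega\cap U_j$
such that, for each $x\in W\cap\Omega_j$,
\begin{enumerate}
\item $dd^c\varphi_j\geq\theta\omega$ on $B_j(x,4t\delta_j(x))$;
\item $M_j\varphi_j(x,s)=M_j\varphi(x,s)$ for $s=t\delta_j(x)$ and for
$s=3t\delta_j(x)$.
\end{enumerate}
Then there is a continuous strictly psh function $\Psi$ on $W$ with
\begin{equation}\label{eq:Psi}
\Psi(x)\geq M_j\varphi(x,t\delta_j(x))+\eps\log(1/\delta(x))-C
\qquad(x\in W\cap\Omega_j).
\end{equation}
\end{proposition}
\begin{proof}
We fix $\eps$ at the end, and take $t$ small in terms of $\eps$. By (F3), the
function $-M_jV(x,s)$ is positive and concave in $\log s$ for $s<\delta_j(x)$.
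Interpolation between the radii $t\delta_j$ and $\delta_j$ gives, for
$1\leq\Lambda<1/t$,
\begin{equation}\label{eq:slope}
0\leq M_j\varphi(x,\Lambda t\delta_j)-M_j\varphi(x,t\delta_j)
\leq-\log\Big(1-\frac{\log\Lambda}{\log(1/t)}\Big).
\end{equation}
For fixed $\Lambda$ the right side tends to zero with $t$. It does not depend on
$x$ or $V$.

Choose $\theta'=c\theta$ so that $f_j=\varphi_j-\theta'|z_j|^2$ is psh on the
balls in (1). On $W\cap\Omega_j$ define the continuous function
\[
\Psi_j(x)=M_jf_j(x,t\delta_j(x))-\eps\log\delta_j(x)+\theta'|z_j(x)|^2 .
\]
By (2), at the radii $s=t\delta_j$ and $s=3t\delta_j$ we have
\begin{equation}\label{eq:compare}
M_jf_j(x,s)=M_j\varphi(x,s)-\theta'|z_j(x)|^2+O(t).
\end{equation}
With \eqref{eq:slope}, this shows that $M_jf_j(x,\cdot)$ increases by at most
$\eps$ between these radii when $t$ is small. It is convex in $\log s$, so
$M_jf_j(x,s)-\eps\log s$ is nonincreasing for $s\leq t\delta_j(x)$. Therefore
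\[
\Psi_j(x)-\theta'|z_j(x)|^2-\eps\log t
=\inf_{0<s<t\delta_j(x)}\big(M_jf_j(x,s)-\eps\log s\big).
\]
Over a small coordinate ball, the set
$\{(x,\zeta):\operatorname{Re}\zeta<\log(t\delta_j(x))\}$ is pseudoconvex,
because $-\log\delta_j$ is psh. By (F3) and (F4), the infimum is psh. Hence
$dd^c\Psi_j\geq c\theta\omega$.

There is a constant $\Lambda$ such that
$B_j(x,t\delta_j)\subset B_k(x,\Lambda t\delta_k)$ for
$x\in\Omega_j\cap\Omega_k$ and all small $t$. Also $\log(\delta_j/\delta_k)$ is
bounded there. By \eqref{eq:slope} and \eqref{eq:compare}, we get
$|\Psi_j-\Psi_k|\leq C\eps$ for small $t$, where $C$ depends only on the charts.
Lemma~\ref{lem:glue} gives a continuous function $\Psi$ which satisfies
\eqref{eq:Psi} and $dd^c\Psi\geq(c\theta-C\eps)\omega$. It remains to choose
$\eps$ so small that $c\theta-C\eps>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stein}]
Take $v$ from Proposition~\ref{prop:super} in case (A), and put
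$\varphi=-\log(-v)$. By \eqref{eq:chain} and \eqref{eq:super},
$dd^c\varphi\geq\lambda\omega$. Apply Proposition~\ref{prop:regularize} with
$V=v$, $\varphi_j=\varphi$, $\theta=\lambda$, and $W=\Omega$. On the test ball
$B=B_j(x,t\delta_j(x))$ we have
\[
\inf_B|v|\leq\av_B|v|\leq C\log(e/\delta(x)).
\]
Thus \eqref{eq:Psi} gives
\[
\Psi\geq\eps\log(1/\delta)-\log\log(e/\delta)-C .
\]
So $\Psi$ is a continuous strictly psh exhaustion, and $\Omega$ is Stein by (F6).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
A Stein manifold has a smooth strictly psh function $\rho$. A positive cycle $S$
would satisfy $0<\langle S,dd^c\rho\rangle=0$.

Conversely, suppose that $X$ carries no positive cycle. Then $X$ is noncompact,
since otherwise $\omega^{n-1}$ would be one. Let $\Phi$ be a continuous psh
exhaustion. The components of $\{\Phi<k+3\}$ are locally pseudoconvex domains,
so they are Stein by Theorem~\ref{thm:stein}. For each $k\geq1$ choose a smooth
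strictly psh function $\rho_k$ on $\{\Phi<k+3\}$, with $0\leq\rho_k\leq1$ on
$\{\Phi\leq k+2\}$. Define
\[
\tilde\rho_k=\max\{\rho_k,2(\Phi-k)\}\ \text{ on }\{\Phi<k+2\},\qquad
\tilde\rho_k=2(\Phi-k)\ \text{ on }\{\Phi>k+1\}.
\]
This function is continuous, nonnegative, and psh on $X$, and it equals $\rho_k$
on $\{\Phi<k\}$. Hence $\Phi+\sum_k2^{-k}\tilde\rho_k$ is a continuous strictly
psh exhaustion, and (F6) applies.
\end{proof}

\section{Smooth boundaries}\label{sec:smooth}
Throughout this section we are in case (B). There may now be positive cycles in
the interior, and \eqref{eq:eigen} may have no negative solution. We first
construct a coefficient $a$ for Proposition~\ref{prop:super} which vanishes on
$K$ and is close to one, in the mean, near the boundary. We may enlarge $K$ so
that it has nonempty interior.

\begin{lemma}\label{lem:w}
There are a constant $\kappa>0$ and a psh function $w$ on $\Omega$, with
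$-1\leq w<0$ and $w=-1$ on $K$, such that
\begin{equation}\label{eq:w}
\av_B|w|\leq C\ell(B)\,\delta(x)^\kappa
\end{equation}
for every test ball $B=B_j(x,s)$ with $\delta(x)\leq\delta_0$.
\end{lemma}
\begin{proof}
Let $\chi\geq0$ be a cutoff with compact support in $\Omega$, equal to one near
$K$. Put $F(x,t)=c\,\chi(x)e^{t+R}$. Then $F(x,\psi-R)=c\,\chi e^\psi$, so
Lemma~\ref{lem:dirichlet} applies for a fixed small $c$ and all large regular
values $R$. Choose $\eps$ with
$\eps R^2e^{\kappa_0R}\int_\Omega\omega^n\leq1$. The solution satisfies
$-R\leq u\leq1$. By (F1), the functions $(u-1)/R$ converge in $L^1_\loc$, along
a sequence $R\to\infty$, to a psh function $w$ with $-1\leq w\leq0$.

By (F2),
\[
c\int\chi e^{u+R}\omega^n\leq\int_{\supp\chi}\omega_u^n\leq CR^n .
\]
Jensen's inequality gives $\int\chi(u+R)\omega^n\leq C\log R$. Thus $w=-1$ on
$\{\chi>0\}$. In particular $w=-1$ on $K$, and $w<0$ by the maximum principle.

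On $\{g>0\}\setminus\supp\chi$ we have $\omega_u^n\leq\eps\omega^n$. Using (F2)
and $g\leq R$, we find that the expression in parentheses in \eqref{eq:avB} is at
most $CR^{n+2}$. Divide \eqref{eq:avB} by $R^{n+2}$, let $R\to\infty$, and use
H\"older's inequality. This gives \eqref{eq:w} with $\kappa=\kappa_1/(n+2)$.
\end{proof}

\begin{lemma}\label{lem:hopf}
Every psh function $v<0$ on $\Omega$ lies in $L^1(\Omega)$ and satisfies
$|v|\geq c\,\delta$ for some $c>0$.
\end{lemma}
\begin{proof}
The function $|v|$ is superharmonic for the Laplacian $\Delta=\tr_\omega dd^c$.
Solve $-\Delta G=\nu/\omega^n$ on $\Omega$, with $G=0$ on $\partial\Omega$. By
Hopf's lemma, $G$ is comparable to $\delta$, and $|\partial G|\geq c$ near
$\partial\Omega$. On $\supp\nu$ we have $|v|\geq cG$ for some $c>0$. The maximum
principle extends this inequality to $\Omega$.

Let $\chi$ be smooth and convex, equal to zero near $0$, with $0\leq\chi'\leq1$.
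Then $\chi(G)\geq0$ has compact support, so
$\int|v|\,\Delta\chi(G)\,\omega^n\leq0$. This gives
\[
\int|v|\,\chi''(G)\,|\partial G|^2\,\omega^n\leq\int|v|\,d\nu .
\]
Let $\chi''$ increase to the characteristic function of $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Take $w$ from Lemma~\ref{lem:w}, put $a=1+w$, and take $v$ from
Proposition~\ref{prop:super}. Choose $\sigma\in(0,1)$ with
$\kappa(1-\sigma)>(2n+3)\sigma$. Put
\[
V=-|v|^\sigma|w|^{1-\sigma},\qquad
\varphi=-\log(-V)=-\sigma\log|v|-(1-\sigma)\log|w| .
\]
The function $V$ is psh, because it is a convex nondecreasing function of
$(v,w)$. By \eqref{eq:chain} and \eqref{eq:super},
\begin{equation}\label{eq:phi}
dd^c\varphi\geq\sigma\lambda a^2\omega .
\end{equation}

The coefficient $a$ might still be small at some points near the boundary. We
remove these points by taking a maximum. On $\Omega\cap U_j$ put
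\[
p_j=-2\sigma\log\delta_j+|z_j|^2,\qquad \varphi_j=\max\{\varphi,p_j\}.
\]
Then $dd^cp_j\geq c\,\omega$. Where $a\leq1/2$ we have $|w|\geq1/2$, and
Lemma~\ref{lem:hopf} gives $\varphi\leq\sigma\log(1/\delta)+C$. Consequently
there is $\delta_1>0$ such that, on $\{|z_j|<3,\ \delta<\delta_1\}$, the
inequality $\varphi\geq p_j$ implies $a>1/2$. Apply \eqref{eq:chain} and
\eqref{eq:phi} to $k^{-1}\log(e^{k\varphi}+e^{kp_j})$, and let $k\to\infty$. We
obtain a constant $\theta>0$ with
\begin{equation}\label{eq:phij}
dd^c\varphi_j\geq\theta\omega\quad\text{on }\{|z_j|<3,\ \delta<\delta_1\}.
\end{equation}

Let $\eps$ and $t$ be given by Proposition~\ref{prop:regularize} for this
$\theta$. For $x\in\Omega_j$ put $B=B_j(x,t\delta_j(x))$. Lemma~\ref{lem:hopf}
gives $\av_B|v|\leq C\delta(x)^{-2n}$. By H\"older's inequality and
\eqref{eq:w},
\[
\inf_B|V|\leq(\av_B|v|)^\sigma(\av_B|w|)^{1-\sigma}
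\leq C\log(e/\delta(x))\,\delta(x)^{\kappa(1-\sigma)-2n\sigma}.
\]
For small $\delta(x)$, the choice of $\sigma$ therefore gives
\begin{equation}\label{eq:large}
M_j\varphi(x,t\delta_j(x))\geq3\sigma\log(1/\delta(x)).
\end{equation}
On $B_j(x,3t\delta_j(x))$ we have $p_j\leq2\sigma\log(1/\delta(x))+C$, which is
smaller than the right side of \eqref{eq:large} when $\delta(x)$ is small. So
hypothesis (2) of Proposition~\ref{prop:regularize} holds on
$W=\{\delta<\delta_2\}$, for some $\delta_2>0$. After decreasing $\delta_2$,
hypothesis (1) holds by \eqref{eq:phij}.

We obtain a continuous strictly psh function $\Psi$ on $W$. By \eqref{eq:Psi}
and \eqref{eq:large}, it tends to $+\infty$ at $\partial\Omega$. Choose $C$
larger than the maximum of $\Psi$ on $\{\delta=\delta_2/2\}$. Take
$\max\{\Psi,C\}$ on $\{\delta\leq\delta_2/2\}$, and the constant $C$ on the rest
of $\Omega$. This is a continuous exhaustion which is strictly psh outside a
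compact set, so $\Omega$ is $1$-convex by (F6).
\end{proof}

\section{Applications}\label{sec:applications}
We prove the topological criteria, return to Gauduchon metrics, and give
examples which show the scope of the hypotheses.

\subsection{Topological criteria and Gauduchon metrics}
\begin{proof}[Proof of Corollary~\ref{cor:topology}]
If $\omega=d\eta$ near a compact set $F$, a positive cycle $S$ in $F$ would
satisfy $0<\langle S,\omega\rangle=\langle S,d\eta\rangle=0$. So $F$ carries
none. Part (1) follows from Theorems~\ref{thm:stein} and~\ref{thm:criterion}.
In part (2), the sets $\partial\Omega$ and $\overline\Omega$ have neighborhoods
which are homotopy equivalent to $\partial\Omega$ and $\Omega$, respectively.
Apply Theorems~\ref{thm:smooth} and~\ref{thm:stein}.
\end{proof}

A Hermitian metric $\alpha$ is \emph{Gauduchon} if $\ddbar\alpha^{n-1}=0$.

\begin{corollary}
Let $X$ be a K\"ahler manifold with a continuous psh exhaustion. If every
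Hermitian conformal class on $X$ contains only one Gauduchon metric up to
scaling, then $X$ carries a positive cycle.
\end{corollary}
\begin{proof}
Otherwise $X$ is Stein by Theorem~\ref{thm:criterion}. By
\cite[Proposition~4.5]{Yin}, a connected Stein manifold of dimension at least
two has two conformal Gauduchon metrics whose ratio is not constant.
\end{proof}

\subsection{Examples}
\begin{example}
Let $\Omega$ be a domain with smooth Levi-flat boundary $\{\varrho=0\}$ in a
K\"ahler surface. A positive cycle $S$ in $\partial\Omega$ satisfies
$\varrho S=0$, and hence $d\varrho\wedge S=0$. So $S$ is directed by the Levi
foliation, and it defines a transverse invariant measure \cite{Sullivan}. If
there is no such measure, Theorem~\ref{thm:smooth} shows that $\Omega$ is
$1$-convex. For real analytic hypersurfaces in algebraic surfaces this is due to
Canales Gonz\'alez \cite{Canales}. The boundary always carries a
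$\ddbar$-closed positive current \cite{Garnett}, so the criterion of
\cite{Sibony} does not apply to it.
\end{example}

\begin{example}
Let $X$ be a compact K\"ahler surface with $h^{1,1}=1$, such as a fake
projective plane. Then every pseudoconvex domain $\Omega\Subset X$ with smooth
boundary is Stein.
\end{example}
\begin{proof}
The class of a positive cycle is a positive multiple of the class of $\omega$,
so its square is positive. A cycle in $\partial\Omega$ can be moved off its own
support by the flow of a transverse vector field, so its square would be zero.
Theorem~\ref{thm:smooth} therefore shows that $\Omega$ is $1$-convex. An
exceptional curve would have negative square, so there is none.
\end{proof}

\begin{example}
The hypothesis on cycles cannot be replaced by the absence of compact curves.
Let $G$ be the quotient of $\C^2$ by the group generated by $(1,0)$, $(0,1)$,
and $(\ii,\sqrt2)$, as in \cite[Example~5.8]{Yin}. The function
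$f=\operatorname{Im}z_2$ is proper and pluriharmonic on $G$. The lines
$\{z_2=\text{const}\}$ inject into $G$ and are dense in the level sets of $f$.
Hence $\Omega=\{|f|<1\}$ contains no compact curve, and all its holomorphic
functions are constant. Each level set carries the positive cycle
$dd^c|f-c|$. On the other hand, the conditions in Theorems~\ref{thm:stein}
and~\ref{thm:smooth} are sufficient conditions, and we do not claim that they
are necessary. For instance, $\C^n\subset\PP^n$ is Stein, and its closure
contains lines.
\end{example}

\begin{thebibliography}{99}
\bibitem{Blocki} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere
operator}, Bull. Polish Acad. Sci. Math. \textbf{41} (1993), 151--157.
\bibitem{BK} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of
plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. \textbf{135}
(2007), 2089--2093.
\bibitem{Brunella} M. Brunella, \emph{On the dynamics of codimension one
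holomorphic foliations with ample normal bundle}, Indiana Univ. Math. J.
\textbf{57} (2008), 3101--3113.
\bibitem{Canales} C. Canales Gonz\'alez, \emph{Levi-flat hypersurfaces and their
complement in complex surfaces}, Ann. Inst. Fourier \textbf{67} (2017),
2423--2462.
\bibitem{Chiose} I. Chiose, \emph{The K\"ahler rank of compact complex
manifolds}, J. Geom. Anal. \textbf{26} (2016), 603--615.
\bibitem{Demailly92} J.-P. Demailly, \emph{Regularization of closed positive
currents and intersection theory}, J. Algebraic Geom. \textbf{1} (1992),
361--409.
\bibitem{DemaillyBook} J.-P. Demailly, \emph{Complex analytic and differential
geometry}, online book, 2012.
\bibitem{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of
the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159}
(2004), 1247--1274.
\bibitem{DDK} B. Deroin, C. Dupont, and V. Kleptsyn, \emph{Convexity of
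complements of limit sets for holomorphic foliations on surfaces}, Math. Ann.
\textbf{388} (2024).
\bibitem{DO} K. Diederich and T. Ohsawa, \emph{Harmonic mappings and disc
bundles over compact K\"ahler manifolds}, Publ. Res. Inst. Math. Sci.
\textbf{21} (1985), 819--833.
\bibitem{DG} F. Docquier and H. Grauert, \emph{Levisches Problem und Rungescher
Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. \textbf{140}
(1960), 94--123.
\bibitem{DF} H. Donnelly and C. Fefferman, \emph{$L^2$-cohomology and index
theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.
\bibitem{Elencwajg} G. Elencwajg, \emph{Pseudo-convexit\'e locale dans les
vari\'et\'es k\"ahl\'eriennes}, Ann. Inst. Fourier \textbf{25} (1975), 295--314.
\bibitem{Garnett} L. Garnett, \emph{Foliations, the ergodic theorem and Brownian
motion}, J. Funct. Anal. \textbf{51} (1983), 285--311.
\bibitem{Grauert} H. Grauert, \emph{Bemerkenswerte pseudokonvexe
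Mannigfaltigkeiten}, Math. Z. \textbf{81} (1963), 377--391.
\bibitem{Gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge
theory}, J. Differential Geom. \textbf{33} (1991), 263--292.
\bibitem{GL} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and
totally real submanifolds}, Adv. Math. \textbf{225} (2010), 1185--1223;
arXiv:0910.1851.
\bibitem{HL} R. Harvey and H. B. Lawson, \emph{An intrinsic characterization of
K\"ahler manifolds}, Invent. Math. \textbf{74} (1983), 169--198.
\bibitem{Kiselman} C. O. Kiselman, \emph{The partial Legendre transformation for
plurisubharmonic functions}, Invent. Math. \textbf{49} (1978), 137--148.
\bibitem{MST} S. Mongodi, Z. Slodkowski, and G. Tomassini, \emph{Weakly complete
complex surfaces}, Indiana Univ. Math. J. \textbf{67} (2018), 899--935.
\bibitem{Narasimhan} R. Narasimhan, \emph{The Levi problem for complex spaces
II}, Math. Ann. \textbf{146} (1962), 195--216.
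\bibitem{Popovici} D. Popovici, \emph{Sufficient bigness criterion for
differences of two nef classes}, Math. Ann. \textbf{364} (2016), 649--655.
\bibitem{Sibony} N. Sibony, \emph{Levi problem in complex manifolds}, Math. Ann.
\textbf{371} (2018), 1047--1067; numbering as in arXiv:1610.07768.
\bibitem{Siu} Y.-T. Siu, \emph{Pseudoconvexity and the problem of Levi}, Bull.
Amer. Math. Soc. \textbf{84} (1978), 481--512.
\bibitem{Sullivan} D. Sullivan, \emph{Cycles for the dynamical study of foliated
manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.
\bibitem{Takakura} M. Takakura, \emph{Stein criteria for holomorphic fibre
bundles}, arXiv:2611.01693.
\bibitem{Takeuchi} A. Takeuchi, \emph{Domaines pseudoconvexes infinis et la
m\'etrique riemannienne dans un espace projectif}, J. Math. Soc. Japan
\textbf{16} (1964), 159--181.
\bibitem{Yin} H. Yin, \emph{Existence and uniqueness of conformal Gauduchon
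metrics}, arXiv:2610.17858.
\end{thebibliography}
\end{document}
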